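\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Transition threshold for the pipe Poiseuille flow]{Transition threshold for the 3-D Poiseuille flow in a pipe}
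\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 3-D Navier--Stokes equations near the Poiseuille flow $(0,0,1-r^2)$ in a periodic pipe with a non-slip wall. We prove that for every $\beta>\frac43$ and all large Reynolds numbers $Re$, any perturbation of size at most $Re^{-\beta}$ in $H^4$ gives a global solution which returns to the Poiseuille flow. No symmetry is assumed. Thus the transition threshold of pipe flow is finite, and is at most $\frac43$. The proof rests on resolvent estimates for the velocity and the pressure that are uniform in both wave numbers. We obtain them by solving the problem with an artificial boundary condition and restoring the non-slip condition with an Airy corrector.
\end{abstract}

\maketitle

\section{Introduction}

The flow in a circular pipe is the subject of Reynolds's experiment \cite{Rey}, and it remains the standard example of a transition to turbulence that eigenvalues do not explain. The laminar flow is believed to be linearly stable at every Reynolds number. Nevertheless it breaks down in the laboratory, and the disturbance needed for this gets smaller as $Re$ grows. Following Trefethen et al.\ \cite{TTRD}, one measures this sensitivity as follows.

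\smallskip
{\it For a given norm, find the infimum $\beta_*$ of the exponents $\beta$ such that, for all large $Re$, every perturbation of size at most $Re^{-\beta}$ decays.}
\smallskip

\noindent The number $\beta_*$ is called the transition threshold.

We study this problem in $\Omega=D\times(\R/L_z\mathbb Z)$, where $D$ is the unit disc and the period $L_z>0$ is fixed. Points are written $(x,z)$, and $(r,\theta)$ are the polar coordinates of $x$. The Poiseuille flow is $Ve_z$ with $V=1-r^2$. Its perturbation $u=(u_\perp,w)$, where $w$ is the axial component, solves
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tu-\nu\Delta u+V\pa_zu+(u\cdot\na V)e_z+u\cdot\na u+\na p=0,\\
&\dv u=0,\qquad u|_{r=1}=0,\qquad u|_{t=0}=u_0,
\end{aligned}\right.
\end{equation}
with $\nu=Re^{-1}$ and $p$ periodic in $z$.

For plane flows, much is known in Sobolev spaces.
\begin{itemize}
\item For the Couette flow in $\T\times\R\times\T$, one has $\beta_*\le\frac32$ by \cite{BGM}, and $\beta_*\le1$ by \cite{WZ}.
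\item For the Couette flow between non-slip walls, $\beta_*\le\frac12$ in 2-D \cite{CLWZ} and $\beta_*\le1$ in 3-D \cite{CWZ-C}. See \cite{CLSZ,LSZ} for other 2-D profiles.
\item For the 3-D plane Poiseuille flow between non-slip walls, $\beta_*\le\frac74$ \cite{CDLZ}.
\end{itemize}

For the pipe, experiments and computations give exponents between $1$ and $\frac32$, depending on the disturbance and on how it is measured \cite{TCH,Mes,HJM,PM}. The conjecture is that $\beta_*\le1$; see \cite{TTRD,CWZ-P}. The closest rigorous result is due to Chen, Wei and Zhang \cite{CWZ-P}, who proved linear stability in the periodic pipe for small $\nu$ and left the threshold problem open. A bound on the spectrum does not say how the basin of attraction depends on $\nu$. To our knowledge, no finite bound on $\beta_*$ was known for 3-D perturbations of pipe flow.

We write $\bar u$ for the average of $u$ in $z$, and $u_{\ne}=u-\bar u$. Our result is the following.

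\begin{theorem}\label{main}
Let $L_z>0$ and $\beta>\frac43$. There exist $\nu_0,c_0,C>0$ with the following property. Let $0<\nu\le\nu_0$, and let $u_0\in H^4(\Omega)\cap H^1_0(\Omega)$ be divergence free with $\e:=\|u_0\|_{H^4}\le\nu^\beta$. Then the strong solution of \eqref{NS} is global, and
\begin{gather*}
\|\bar u_\perp(t)\|_{H^1}+\nu\|\bar w(t)\|_{H^1}\le C\e\,e^{-c_0\nu t},\\
\nu^{\frac13}\big\|e^{c_0\sqrt\nu\,t}\,\na u_{\ne}\big\|_{L^\infty L^2}
+\nu^{\frac12}\big\|e^{c_0\sqrt\nu\,t}\,\na u_{\ne}\big\|_{L^2L^2}
+\big\|e^{c_0\sqrt\nu\,t}\,x\cdot u_{\ne}\big\|_{L^2L^2}\le C|\log\nu|^C\e .
\end{gather*}
In particular, $\beta_*\le\frac43$ in $H^4$.
\end{theorem}

The factor $\nu$ in front of $\bar w$ reflects the lift-up effect: rolls of size $\e$ create a streak of size $\e/\nu$. The rate $\nu^{1/2}$ is the enhanced dissipation, and the bound on $x\cdot u_\ne$ is the inviscid damping. If the streak had to stay below the rate $\nu^{1/2}$, one could not go beyond the exponent $\frac32$. Theorem \ref{main} allows streaks of size almost $\nu^{1/3}$, and so it rules out the value $\beta_*=\frac32$ for smooth perturbations in a pipe of fixed period. We do not reach the conjectured exponent $1$, and our constants depend on $L_z$.

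The main idea comes from the work of Chen, Li, Wei and Zhang \cite{CLWZ} on the 2-D Couette flow. One first solves the resolvent problem with a boundary condition that suits the vorticity. One then adds a boundary layer, built from the Airy function, whose coefficient is fixed by the slip of the first solution. Space-time estimates follow from Plancherel's theorem in time. We apply this to the formulation of the pipe problem found in \cite{CWZ-P}. Straightening the streak by a change of variables is an idea used for the Couette flow in \cite{BGM,WZ,CWZ-C}. What is new here is a set of estimates for the full velocity and the pressure under an $L^2$ force, uniform up to the axis, where the shear vanishes.

\section{The linearized equation and key ideas of the proof}

Throughout, $\nu$ is small and $\Lambda=|\log\nu|$. We write $a\lesssim b$ if $a\le Cb$, and $a\lessapprox b$ if $a\le C\Lambda^Cb$. The constant $C$ may depend on $L_z$, and in Section 6 on $\beta$.

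\subsection{The linearized equation}
Let $W=x\cdot u=ru_r$, so that $u\cdot\na V=-2W$. The linearized equations with a force are
\begin{equation}\label{LNS}
\pa_tu-\nu\Delta u+V\pa_zu-2We_z+\na p=f,\qquad\dv u=0,\qquad u|_{r=1}=0.
\end{equation}
A function has mode $(n,k)$ if it has the form $g(r)e^{i(n\theta+kz)}$. A vector field has this mode if its cylindrical components do. We consider $k\ne0$. By reflection and conjugation we may assume that $n\ge0$ and $k\ge2\pi/L_z$. For a fixed mode we use $\langle f,g\rangle=\int_0^1f\cdot\bar g\,r\,dr$ and its norm $\|\cdot\|$. The operators $\na,\Delta$ and the Sobolev norms are the 3-D ones. With $\kappa=(n^2+k^2)^{1/2}$ we have $\kappa\|g\|\lesssim\|\na g\|$ and $\kappa\|g\|_{H^1}\lesssim\|g\|_{H^2}$.

Replace $\pa_t$ by $-\gamma+i\lambda$, where $\lambda\in\R$ and $0\le\gamma\le\gamma_0\nu^{1/2}$ for a small constant $\gamma_0$. We get
\begin{equation}\label{res}
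qu-\nu\Delta u-2We_z+\na p=f,\qquad\dv u=0,\qquad u|_{r=1}=0,
\end{equation}
where
\[
q=ik\phi-\gamma,\qquad\phi=c-r^2,\qquad c=1+\lambda/k\in\R.
\]

Suppose first that $n\ge1$. Following \cite{CWZ-P}, set
\begin{gather*}
b=n^2+k^2r^2,\qquad m=\frac{n^2}b,\qquad\sigma=\frac{b'}b,\qquad\tau=\frac{(r\sigma)'}r=\frac{4k^2n^2}{b^2},\\
\Delta_1=\Delta-\sigma\pa_r=\frac br\pa_r\frac rb\pa_r-\frac b{r^2},\qquad\Delta_1^*=\Delta+\sigma\pa_r+\tau .
\end{gather*}
Then $\Delta^2=\Delta_1^*\Delta_1$ by \cite[Lemma 2.1]{CWZ-P}. With $\Xi=ne_z-kre_\theta$, define
\[
\cC_1f=-x\cdot\curl\curl f=-i\,\Xi\cdot\curl f,\qquad\cC_2f=\cC_1f-\frac{2ikn}b\,\Xi\cdot f .
\]
Both operators vanish on gradients. The condition $\dv u=0$ reads
\begin{equation}\label{div}
W'+inu_\theta+ikrw=0,
\end{equation}
and it gives $\Delta W=x\cdot\Delta u-2ikw$. Hence
\[
U:=\cC_1u=x\cdot\Delta u,\qquad Z:=\cC_2u=\Delta_1W,
\]
and
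\begin{align*}
\cC_1(qu-2We_z)&=qU,&\cC_1\Delta u&=2\Delta U-\Delta^2W,\\
\cC_2(qu-2We_z)&=qZ+4ikmW,&\cC_2\Delta u&=\Delta_1U.
\end{align*}
We arrive at the system of \cite{CWZ-P}, with $H_j=\cC_jf$:
\begin{equation}\label{sys}
\left\{\begin{aligned}
&qU-\nu(2\Delta U-\Delta_1^*Z)=H_1,\\
&qZ-\nu\Delta_1U+4ikmW=H_2,\qquad Z=\Delta_1W.
\end{aligned}\right.
\end{equation}
The non-slip condition implies
\begin{equation}\label{bc}
W(1)=W'(1)=0,\qquad U(1)=Z(1).
\end{equation}

For scalar functions let $\|g\|_1^2=\|\na g\|^2=\|g'\|^2+\|b^{1/2}g/r\|^2$. We write $H^1_0$ for the functions of finite norm with $g(1)=0$, and $\|\cdot\|_{-1}$ for the dual norm. Since $|\Xi|+|\na\Xi|\lesssim\kappa$, $|kn\Xi/b|\le k$ and $|kn/b|+r|(kn/b)'|\lesssim k$, we have
\begin{equation}\label{force}
\|\cC_jf\|_{-1}\lesssim\kappa\|f\|,\qquad\|\cC_jf\|_1\lesssim\kappa\|f\|_{H^2}.
\end{equation}

When $n=0$, we divide $\cC_1$ by $r$. The functions $U=Z=ik(\curl u)_\theta$, with $u_r$ in the place of $W$, then satisfy \eqref{sys} and \eqref{bc}, provided that we put $\sigma=\tau=m=0$ and take $\Delta$ and $\|\cdot\|_1$ with angular number $1$. Here $\cC_1f=\cC_2f=ik(\curl f)_\theta$, and \eqref{force} still holds. With this convention, \emph{we always have $n\ge1$ in \eqref{sys}}.

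In both cases $0\le\sigma\le2/r$, $0\le m\le1$, $|m'|\le2/r$, and $r^2m$ is nondecreasing. Also $0\le r^2\tau\le\min(1,\frac{16}{27}b)$. Integration by parts gives, for $g\in H^1_0$,
\begin{equation}\label{coer}
-\re\langle\Delta_1g,g\rangle=\|g\|_1^2-\tfrac12\langle\tau g,g\rangle\ge\tfrac{19}{27}\|g\|_1^2,\qquad\langle mg,\Delta_1g\rangle\le0 .
\end{equation}
In particular $\|\Delta_1g\|_{-1}\simeq\|g\|_1\simeq\|\Delta_1^*g\|_{-1}$.

\subsection{Key ideas and structure of the paper}
A simple energy estimate handles \eqref{res} outside the range
\begin{equation}\label{range}
|c|\le c_*:=2+L_z,\qquad\nu\kappa^2\le C_*,
\end{equation}
where $C_*$ is fixed in Section 4.3. In this range we write $c_+=\max(c,0)$ and
\[
h_0=\nu/k,\qquad N=\max(n,1)+k\sqrt{c_+},\qquad\ell_0=1+k\sqrt{c_+}.
\]
Note that $N\lesssim\kappa$ and $kN\gtrsim\kappa\ell_0$.

In Section 3 we study \eqref{sys} with $U=Z=W=0$ at the wall. This condition plays the role of the Navier-slip condition in \cite{CLWZ}. The energy identity controls $\na U$ but not $\na Z$. We recover $\na Z$, together with the inviscid damping, from an inequality for the Rayleigh equation which contains a free parameter.

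In Section 4 we subtract an Airy corrector from the non-slip solution and obtain a bound on $W$. The other components and the pressure are then estimated from \eqref{res}. We measure the force in a norm $Y$, which is at most the $L^2$ norm and is smaller by a factor $\nu^{1/2}$ on smooth fields. The central estimate is
\[
\nu\|u\|_{H^2}+\|\na p\|_Y\lessapprox\nu^{-1/3}\|f\|_Y .
\]
Section 5 turns it into a space-time estimate.

In Section 6 we straighten a streak of size $\eta=\e/\nu$. This produces errors of the form $\eta\nu\na^2u$ and $\eta\na p$. By the estimate above they are harmless when $\eta\ll\nu^{1/3}$, which explains the exponent $\frac43$. The corrector is constructed in Section 7, and the appendix contains three elementary inequalities.

\section{Resolvent estimates with artificial boundary condition}

In this section we assume \eqref{range}.

\subsection{An estimate for the Rayleigh equation}

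\begin{lemma}\label{ray}
Let $\iota\in\{0,1\}$ and $\nu^2\le h\le1$. Suppose that $\zeta,\psi\in H^1_0$ satisfy
\begin{equation}\label{rayeq}
\phi\zeta+4\iota m\psi=G+\widetilde G,\qquad\Delta_1\psi=\zeta .
\end{equation}
Set $K=h^{1/2}\|\zeta\|_1+h^{-1/2}\|G\|_{-1}+\Lambda^2N^{-1/2}\|\widetilde G\|_1$. Then
\begin{equation}\label{ray1}
N^{1/2}\|\zeta\|_{-1}\lesssim K .
\end{equation}
Moreover, for any $\varphi$, with no condition at $r=1$,
\begin{equation}\label{ray2}
N^{1/2}|\langle\zeta,\varphi\rangle|\lesssim\Lambda^2K\|\varphi\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\epsilon_0\le\frac14$ be a small constant, to be fixed in Step 2 below.

\smallskip
{\bf Case 1.} $c_+^2\le\epsilon_0^{-3}N^3h$.

Put $R=r+\sqrt{c_+}$. Since $N/R\le n/r+k$, we have
\begin{equation}\label{Rw}
|\langle\zeta,\varphi\rangle|\lesssim N^{-1}\|R\zeta\|\,\|\varphi\|_1\quad\text{for all }\varphi .
\end{equation}
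Pairing \eqref{rayeq} with $\zeta$, and using \eqref{coer} and then \eqref{Rw}, we get
\[
\|R\zeta\|^2\lesssim c_+\|\zeta\|^2+|\langle G+\widetilde G,\zeta\rangle|
\lesssim N^{-1}\big(c_+\|\zeta\|_1+\|\widetilde G\|_1\big)\|R\zeta\|+K^2 .
\]
Thus $\|R\zeta\|\lesssim N^{1/2}K$, and both claims follow from \eqref{Rw}.

\smallskip
{\bf Case 2.} $c>0$ and $c^2>\epsilon_0^{-3}N^3h$.

Let $\rho=(ch)^{1/3}$ and $\omega=|\phi|+\rho$. Then $N\rho\le\epsilon_0c$ and $hN\le\rho^2$. Fix an even cutoff $0\le\chi_*\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $\chi_0=\chi_*(\phi/\rho)$ and $\chi=(1-\chi_0)/\phi$, so that
\begin{equation}\label{split}
\zeta=\chi_0\zeta+\chi\big(G+\widetilde G-4\iota m\psi\big).
\end{equation}
Let $X$ be either $\chi$ or $\chi_0/\rho$. Then $|X|\lesssim\omega^{-1}$ and $|X'|\lesssim r\omega^{-2}\le\sqrt c\,\omega^{-2}+\omega^{-3/2}$. By Lemma \ref{weight},
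\begin{equation}\label{Xphi}
\|X\varphi\|_1\lesssim(hN)^{-1/2}\|\varphi\|_1,\qquad|\langle G+\widetilde G,X\varphi\rangle|\lesssim N^{-1/2}K\|\varphi\|_1,
\end{equation}
where the second bound requires $\varphi\in H^1_0$. Put
\[
S=\rho\sup_{|\phi|\le2\rho}|\zeta|,\qquad B=\rho^{1/2}\|\zeta\|,\qquad I=N^{1/2}\|\psi\|_1 .
\]
On the support of $\chi_0$ we have $r^2\ge c/2$. So Lemma \ref{weight} and the inequality $r|\zeta|^2\le2\|\zeta\|\|\zeta'\|$ give
\begin{equation}\label{layer}
\int_0^1\chi_0|\zeta||\varphi|\,r\,dr\lesssim N^{-1/2}S\|\varphi\|_1,\qquad S^2\lesssim BK .
\end{equation}

{\it Step 1. Estimate of $S$.} We pair \eqref{split} with $\rho\zeta$. We have $\rho\|\chi\zeta\|_1\lesssim h^{-1/2}(K+B)$, and $\rho^{1/2}\|\chi(\widetilde G,\psi)\|\lesssim K+I$ by Lemma \ref{weight}. Hence
\[
B^2\lesssim S^2+K(K+B)+(K+I)B .
\]
With \eqref{layer} this gives $B\lesssim K+I$, and so
\begin{equation}\label{Sest}
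S^2\lesssim K(K+I).
\end{equation}

{\it Step 2. The nonlocal term.} Let $\iota=1$. We claim that
\begin{equation}\label{Pest}
P:=4\int_0^1\chi m|\psi|^2r\,dr\le\tfrac23\|\psi\|_1^2+CN^{-1/2}(K+S)\|\psi\|_1 .
\end{equation}
Extend $\psi$ by zero for $r>1$, and regard $g=m|\psi|^2$ as a function of $t=r^2$. We have $|\psi|\lesssim\|\psi\|_1$ and $|\psi(r_1)-\psi(r_2)|\le|\log(r_1/r_2)|^{1/2}\|\psi\|_1$. Therefore
\begin{equation}\label{hol}
|g(t)-g(c)|\lesssim|t/c-1|^{1/2}\|\psi\|_1^2\quad\text{for }|t-c|\le c/2 .
\end{equation}
Pairing \eqref{rayeq} with $\chi_0\psi/\rho$, and using \eqref{Xphi}, \eqref{layer} and \eqref{hol}, we find
\begin{equation}\label{gc}
g(c)\lesssim N^{-1/2}(K+S)\|\psi\|_1+\epsilon_0^{1/2}\|\psi\|_1^2 .
\end{equation}
Let $0<\epsilon_1\le\frac12$, and split $P=2\int_0^\infty\chi g\,dt$ into three parts. The part $t>(1+\epsilon_1)c$ is nonpositive. Since $\chi$ is odd in $c-t$, \eqref{hol} bounds the part $|t-c|\le\epsilon_1c$ by $C\epsilon_1^{1/2}\|\psi\|_1^2$. For $t<(1-\epsilon_1)c$ we subtract $\psi(\sqrt c)(r/\sqrt c)^n$ from $\psi$ and apply Lemma \ref{hardy}. As $m(r)(r^2/c)^n\le m(\sqrt c)$ there, this part is at most
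\[
\Big(2^{-1/2}\|\psi\|_1+\big(2g(c)/\epsilon_1\big)^{1/2}\Big)^2\le\tfrac35\|\psi\|_1^2+C\epsilon_1^{-1}g(c).
\]
None of the constants in Case 2 has depended on $\epsilon_0$ or $\epsilon_1$ so far. We fix $\epsilon_1$ small and then $\epsilon_0$ small, and \eqref{gc} gives \eqref{Pest}.

{\it Step 3. Proof of \eqref{ray1}.} Pair \eqref{split} with $-\psi$. By \eqref{coer}, \eqref{Xphi} and \eqref{layer},
\[
\tfrac{19}{27}\|\psi\|_1^2\le\iota P+CN^{-1/2}(K+S)\|\psi\|_1 .
\]
Since $\frac23<\frac{19}{27}$, we get $I\lesssim K+S$. Then \eqref{Sest} gives $I+S\lesssim K$, which proves \eqref{ray1}.

{\it Step 4. Proof of \eqref{ray2}.} We cut off $\varphi$ at the wall, as in the weak type estimate of \cite{CLWZ}. Let $\pi_d=(1-(1-r)/d)_+$ with $d=h^{1/3}/2$. For $r\ge\frac12$ we have $|\varphi|\lesssim N^{-1/2}\|\varphi\|_1$ and $|\zeta|\lesssim(1-r)^{1/2}\|\zeta\|_1$. We also have $\omega\gtrsim h^{1/3}$ there, as one sees by treating $c\le\frac18$ and $c>\frac18$ separately. Thus
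\[
|\langle\zeta,\pi_d\varphi\rangle|\lesssim N^{-1/2}K\|\varphi\|_1,\qquad\|\chi(1-\pi_d)\varphi\|_1\lesssim(hN)^{-1/2}\|\varphi\|_1 .
\]
Now pair \eqref{split} with $(1-\pi_d)\varphi\in H^1_0$. The terms with $\chi_0\zeta$, $G$ and $\widetilde G$ are bounded as before. By Lemma \ref{weight}, the term with $\psi$ is at most $C\Lambda^2N^{-1}\|\psi\|_1\|\varphi\|_1$. This proves \eqref{ray2}.
\end{proof}

\subsection{Resolvent estimate for the coupled system}

\begin{proposition}\label{dir}
Let $U,Z,W\in H^1_0$ solve \eqref{sys} with $H_j=F_j+\widetilde F_j$. If $\gamma_0$ is small, then
\[
\cD:=\nu^{1/2}\|(U,Z)\|_1+(kN)^{1/2}\|(U,Z)\|_{-1}\lesssim\Psi:=\nu^{-1/2}\|F\|_{-1}+\Lambda^2(kN)^{-1/2}\|\widetilde F\|_1 .
\]
\end{proposition}

\begin{proof}
Moving $\gamma(U,Z)$ into $F$ increases $\Psi$ by at most $C\gamma_0\cD$. So we may assume $\gamma=0$. Put $Q=U-Z$ and
\[
E_1=\nu^{1/2}\|U\|_1,\qquad E_2=\nu^{1/2}\|Q\|_1,\qquad E_3=(kN)^{1/2}\|Z\|_{-1},\qquad E=E_1+E_2+\Psi .
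\]
After division by $ik$, the two equations of \eqref{sys} have the form \eqref{rayeq}, with $(\zeta,\iota)=(U,0)$ and $(Z,1)$, and with the viscous terms included in $G$. For $h=h_0$ we have $k^{1/2}K\lesssim E$ in both cases. Lemma \ref{ray} gives
\begin{equation}\label{d1}
(kN)^{1/2}\|U\|_{-1}\lesssim E,\qquad|\langle H_j,U\rangle|+|\langle H_j,Z\rangle|\lesssim\Psi E .
\end{equation}
The viscous term in the second equation does not contain $Z$. So for $0<\epsilon_2<1$ the choice $h=\epsilon_2^2h_0$ gives
\begin{equation}\label{d2}
E_3\lesssim\epsilon_2E_2+\epsilon_2^{-1}(E_1+\Psi).
\end{equation}

Pair the first equation with $U$ and the second with $Z$, add, and take the real part. The viscous cross terms cancel, and $\langle mW,Z\rangle$ is real. Thus
\begin{equation}\label{d3}
2E_1^2=\re\big(\langle H_1,U\rangle+\langle H_2,Z\rangle\big)\lesssim\Psi E .
\end{equation}
As in \cite{CWZ-P}, we also use the difference of the two equations:
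\[
qQ-\nu\Delta_1^*Q=-\nu\tau U+4ikmW+H_1-H_2 .
\]
We pair it with $Q$ and note that
\[
|\re\langle ikmW,Q\rangle|=|\re\langle ikmW,U\rangle|\lesssim k\|W\|_1\|U\|_{-1}\lesssim E_3E .
\]
By \eqref{coer} and \eqref{d1}, $E_2^2\lesssim(E_1+E_3+\Psi)E$. Hence $E_2\lesssim E_1+E_3+\Psi$. Fixing $\epsilon_2$ small in \eqref{d2}, we get $E_2+E_3\lesssim E_1+\Psi$. Then \eqref{d3} gives $E_1\lesssim\Psi$, and \eqref{d1} completes the proof.
\end{proof}

\subsection{Resolvent estimate for a scalar equation}
From here to the end of Section 4, we set
\[
\varrho=h_0^{1/4}+\sqrt{c_+},\qquad\delta=(h_0/\varrho)^{1/3},\qquad\rho=\varrho\delta,\qquad\omega=|\phi|+\rho,\qquad\ell=k\varrho .
\]
The number $\delta$ is the width of the critical layer. We have $h_0^{1/3}\lesssim\delta\le\varrho$ and
\begin{equation}\label{scales}
k\rho=\nu\delta^{-2}=\nu^{1/3}\ell^{2/3}\ge(\nu k)^{1/2},\qquad r^2\le2\varrho^2\rho^{-1}\omega .
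\end{equation}

\begin{lemma}\label{scalar}
Let $v$ be a function of axial wave number $k$ with $qv-\nu\Delta v=F$ and $v|_{r=1}=0$. If $\gamma_0$ is small, then
\[
k\|\omega^jv\|\lesssim\|\omega^{j-1}F\|\quad\text{for }j=0,\tfrac12,1 .
\]
\end{lemma}

\begin{proof}
Let $j=1$. By \eqref{scales} we may assume $\gamma=0$. Pairing with $v$ and with $\phi v$ gives
\[
\nu\|\na v\|^2\le\|F\|\|v\|,\qquad k\|\phi v\|^2\le\|F\|\|\phi v\|+2\nu\|\na v\|\|rv\| .
\]
The set $\{r:|\phi|\le\rho\}$ has length $O(\delta)$, and $r|v|^2\le2\|v\|\|\pa_rv\|$. Hence $\rho\|v\|\lesssim\rho\delta\|\na v\|+\|\phi v\|$. Also $\|rv\|\lesssim\delta^{-1}\|\omega v\|$. Therefore
\[
k\|\omega v\|\lesssim\|F\|+\nu\delta^{-1}\|\na v\|\le\|F\|+\big(\|F\|\,k\|\omega v\|\big)^{1/2},
\]
which is the case $j=1$. The same bound holds for the adjoint operator, so $j=0$ follows by duality. The case $j=\frac12$ follows by complex interpolation.
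\end{proof}

\section{Resolvent estimates with non-slip boundary condition}

For vector fields with zero average in $z$, define
\[
\|f\|_Y^2=\inf_{f=f_1+f_2}\Big(\|f_1\|_{L^2}^2+\nu\big\||\pa_z|^{-1/2}f_2\big\|_{H^2}^2\Big).
\]
No boundary or divergence condition is imposed on $f_1,f_2$. This is a Hilbert norm, and different modes are orthogonal for it.

\begin{proposition}\label{resolvent}
If $\gamma_0$ and $\nu$ are small, every solution of \eqref{res} with $k\ne0$ satisfies
\[
\nu^{\frac43}\|u\|_{H^2}+\nu\|\na u\|+\nu^{\frac23}\|(u_\perp,kru)\|+\nu^{\frac12}\kappa^{-\frac12}\|\na W\|+\nu^{\frac13}\|\na p\|_Y\lessapprox\|f\|_Y .
\]
\end{proposition}

We fix a decomposition $f=f_1+f_2$ and put $\cF=\|f_1\|+(\nu/k)^{1/2}\|f_2\|_{H^2}$. It suffices to treat smooth $f_1,f_2$. Indeed, the case $f=0$ and the Fredholm alternative then show that \eqref{res} is uniquely solvable, and one concludes by density.

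\subsection{Estimate of the radial velocity}
The following lemma is proved in Section 7.

\begin{lemma}\label{corr}
Assume \eqref{range}. There exist a number $A$ with $\kappa+h_0^{-1/3}\lesssim A\lesssim h_0^{-1/2}$, and smooth functions $Z_b=\Delta_1W_b$ with $Z_b(1)=1$ and $W_b(1)=0$, such that
\begin{gather*}
\|qZ_b-\nu(2\Delta-\Delta_1^*)Z_b\|_{-1}+\|qZ_b-\nu\Delta_1Z_b\|_{-1}\lesssim(\nu k)^{1/2}A^{-3/2},\\
\|W_b\|_1\lesssim A^{-3/2},\qquad|W_b'(1)|\gtrsim A^{-1}.
\end{gather*}
\end{lemma}

\begin{proposition}\label{radial}
Under \eqref{range}, the solution of \eqref{res} satisfies
\[
\|u_r\|+\|\na W\|\lessapprox\nu^{-1/2}\kappa^{1/2}(\ell_0+\nu k^3)^{-1/2}\cF .
\]
\end{proposition}

\begin{proof}
Let $(U,Z,W)$ be the corresponding solution of \eqref{sys}, \eqref{bc}. For $n\ge1$, and also under our convention for $n=0$, it suffices to bound $\|W\|_1$. With $\alpha=U(1)=Z(1)$ we decompose
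\[
(U,Z,W)=(U_a,Z_a,W_a)+\alpha\,(Z_b,Z_b,W_b).
\]
Then $U_a,Z_a,W_a\in H^1_0$. We apply Proposition \ref{dir} to this triple and call the left side $\cD_a$. We put $\cC_jf_1$ and the two errors of Lemma \ref{corr} into $F$. We put $\cC_jf_2$ and $-4ik\alpha mW_b$ into $\widetilde F$. By \eqref{force},
\begin{equation}\label{Da}
\cD_a\lesssim\Lambda^2\nu^{-1/2}\kappa\cF+\Lambda^2k^{1/2}A^{-3/2}|\alpha| .
\end{equation}
The condition $W'(1)=0$ determines $\alpha$ through $\alpha W_b'(1)=-W_a'(1)$. By Lemmas \ref{corr} and \ref{trace},
\begin{equation}\label{alpha}
A^{-3/2}|\alpha|\lesssim A^{-1/2}\big(d^{3/2}\|Z_a\|_1+d^{-1/2}\|Z_a\|_{-1}\big)\quad\text{for }0<d\le\tfrac12 .
\end{equation}
The choice $d=h_0^{1/4}$ gives
\[
k^{1/2}A^{-3/2}|\alpha|\lesssim A^{-1/2}h_0^{-1/8}\cD_a\lesssim h_0^{1/24}\cD_a .
\]
So the last term of \eqref{Da} is absorbed for small $\nu$, and $\cD_a\lessapprox\nu^{-1/2}\kappa\cF$.

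Next take $d=1/A$ in \eqref{alpha}. Since $\nu A^4\gtrsim kN+\nu\kappa^4$ and $\|Z_a\|_{-1}\le\kappa^{-2}\|Z_a\|_1$, we get
\[
\|W\|_1\lesssim\|Z_a\|_{-1}+A^{-2}\|Z_a\|_1\lesssim(kN+\nu\kappa^4)^{-1/2}\cD_a .
\]
Finally, $kN+\nu\kappa^4\gtrsim\kappa(\ell_0+\nu k^3)$.
\end{proof}

\subsection{The pressure and the $H^2$ norm}
Here \eqref{range} is not assumed. Let $\PP$ be the Leray projection, which is bounded on $H^j(\Omega)$. Separating the Stokes pressure as in \cite{LLP}, we write
\[
\na p=(I-\PP)f+\na p_W+\na p_S,\qquad\na p_W=(I-\PP)(2We_z-ikVu),\qquad\na p_S=\nu(I-\PP)\Delta u .
\]
The function $p_S$ is harmonic, while $\Delta p_W=4ikW$ and $\pa_rp_W(1)=0$. Hence
\begin{equation}\label{pres}
\|\na p_S\|\lesssim\nu\|u\|_{H^2},\qquad\|\na p_W\|\lesssim\|W\|,\qquad\|\na p_W\|_{H^j}\lesssim k\|W\|_{H^{j-1}}\quad(j=1,2).
\end{equation}
With $g=2We_z-\na p_W+\PP f_2$, the equation becomes
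\begin{equation}\label{ueq}
qu-\nu\Delta u+\na p_S=qu-\nu\PP\Delta u=g+\PP f_1 .
\end{equation}
Put $\Theta=\kappa^{-1/2}(\|\na W\|+\|f_2\|_{H^1})$. Then
\begin{equation}\label{gest}
\|g\|_{H^1}\lesssim\kappa^{1/2}\Theta,\qquad|g(1)|\lesssim\Theta,\qquad\kappa^{-1/2}\|f_2\|_{H^1}\lesssim\nu^{-1/2}k^{-1}\cF .
\end{equation}
Integration by parts and the trace inequality give
\[
|\langle g,\Delta u\rangle|\le\|\na g\|\|\na u\|+|g(1)||\pa_ru(1)|\lesssim\Theta\|\na u\|^{1/2}\|u\|_{H^2}^{1/2}.
\]
We pair \eqref{ueq} with $u$ and with $-\Delta u$ and take real parts. Since $\|\PP\Delta u\|\simeq\|u\|_{H^2}$, we obtain
\begin{align}
\nu\|\na u\|^2&=\gamma\|u\|^2+\re\langle g+\PP f_1,u\rangle,\label{en1}\\
\nu\|u\|_{H^2}^2&\lesssim\nu^{-1}\|f_1\|^2+\gamma\|\na u\|^2+k\|ru\|\|\na u\|+\Theta\|\na u\|^{1/2}\|u\|_{H^2}^{1/2}.\label{en2}
\end{align}

We claim that Proposition \ref{resolvent} follows from
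\begin{equation}\label{goal}
\nu^{1/2}\Theta+\nu\|\na u\|+\nu^{2/3}\|(u_\perp,kru)\|\lessapprox\cF .
\end{equation}
Indeed, \eqref{goal} and \eqref{en2} give $\|u\|_{H^2}\lessapprox\nu^{-4/3}\cF$. Thus $\|\na p_S\|_Y\lessapprox\nu^{-1/3}\cF$, and clearly $\|(I-\PP)f\|_Y\lesssim\cF$. By \eqref{pres},
\[
\|\na p_W\|_Y\lesssim\min\big((\nu k)^{1/2},\kappa^{-1}\big)\|\na W\|\lessapprox\min\big(\kappa,(\nu\kappa)^{-1/2}\big)\cF\le\nu^{-1/3}\cF .
\]
It remains to prove \eqref{goal}.

\subsection{Resolvent estimates for large $\nu\kappa^2$ or large $|c|$}
Pairing \eqref{res} with $u$ gives
\begin{equation}\label{triv}
\nu\|\na u\|^2\le2\|u\|^2+\|f\|\|u\|,\qquad k(|c|-1)\|u\|^2\le\|u\|^2+\|f\|\|u\| .
\end{equation}
Also $\|f\|\lesssim(1+\nu^{-1/2}\kappa^{-3/2})\cF$.

Suppose $\nu\kappa^2\ge C_*$. We fix $C_*$ so large that $2\|u\|^2\le\frac\nu2\|\na u\|^2$ in this case. Then $\|\na u\|\lesssim(\nu\kappa)^{-1}\|f\|\lesssim\nu^{-1/2}\cF$, which implies \eqref{goal}.

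Suppose $\nu\kappa^2\le C_*$ and $|c|\ge c_*$. Then \eqref{triv} gives $k\|u\|+\nu^{1/2}\|\na u\|\lesssim\|f\|\lesssim(\nu\kappa)^{-1/2}\cF$. By \eqref{div}, $\|\na W\|\lesssim\kappa\|u\|$. Again \eqref{goal} follows.

\subsection{Resolvent estimates in the range \eqref{range}}
Here $\ell_0+\nu k^3\lesssim k$. So Proposition \ref{radial} and \eqref{gest} give
\begin{equation}\label{Theta}
\Theta\lessapprox\nu^{-1/2}(\ell_0+\nu k^3)^{-1/2}\cF .
\end{equation}
Let $\ell_*=1+\ell=\ell_0+(\nu k^3)^{1/4}$. We have $\ell\gtrsim\nu^{1/4}$, $\ell_*\lesssim k\lesssim\nu^{-1/2}$ and $\ell_*^2\lesssim\ell_0(\ell_0+\nu k^3)$. Define
\begin{gather*}
\cB=k^{1/2}\|\omega^{1/2}u\|,\qquad\cE=\nu^{1/2}\|\na u\|,\qquad\cM=\nu^{5/6}\ell_*^{-1/3}\|u\|_{H^2},\\
\cT=k^{-1/2}\|\omega^{-1/2}g\|+\ell_0^{-1/2}\Theta+\nu^{-1/6}\ell^{-1/3}\|f_1\| .
\end{gather*}
By Lemma \ref{weight} and \eqref{gest}, the first term of $\cT$ is at most $C\Lambda(\kappa/kN)^{1/2}\Theta\lessapprox\ell_0^{-1/2}\Theta$. Therefore
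\begin{equation}\label{Test}
\cT\lessapprox\big(\nu^{-1/2}\ell_*^{-1}+\nu^{-1/6}\ell^{-1/3}\big)\cF\lesssim\nu^{-1/2}\ell_*^{-2/3}\cF .
\end{equation}
By \eqref{scales} we also have
\begin{equation}\label{ru}
k^{-1/2}\|\omega^{-1/2}(g+\PP f_1)\|\le\cT,\qquad k\|ru\|\lesssim\nu^{-1/6}\ell^{2/3}\cB .
\end{equation}

{\bf Step 1.} Estimates of $\na u$ and $kru$.

Since $p_S$ is harmonic, $|\na p_S|\lesssim\|\na p_S\|$ for $r\le\frac12$. Moreover $\int_0^1\omega^{-1}r\,dr\lesssim\Lambda$, and $\omega\gtrsim h_0^{1/3}$ for $r\ge\frac12$. Hence
\[
k^{-1/2}\|\omega^{-1/2}\na p_S\|\lesssim k^{-1/2}h_0^{-1/6}\nu\|u\|_{H^2}\lesssim\cM .
\]
We apply Lemma \ref{scalar} with $j=\frac12$ to the components $u_1\pm iu_2$ and $w$ in \eqref{ueq}. We also use \eqref{en1}, and \eqref{en2} multiplied by $(\nu/\ell_*)^{2/3}$. With \eqref{ru}, these three inequalities become
\[
\cB\lesssim\cM+\cT,\qquad\cE^2\lesssim\gamma_0\cB^2+\cT\cB,\qquad\cM^2\lesssim\cT^2+\cE^2+\cB\cE+\cT(\cE\cM)^{1/2}.
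\]
The first and third give $\cB+\cM\lesssim\cE+\cT$. For small $\gamma_0$ the second then gives $\cB+\cE+\cM\lesssim\cT$. By \eqref{Test} and \eqref{ru},
\[
\nu\|\na u\|+\nu^{2/3}k\|ru\|\lessapprox\cF .
\]

{\bf Step 2.} Estimate of $u_\perp$.

If $\kappa\ge\nu^{-1/3}$, then $\|u\|\lesssim\kappa^{-1}\|\na u\|\lessapprox\nu^{-2/3}\cF$. Let $\kappa\le\nu^{-1/3}$. Proposition \ref{radial} gives $\|u_r\|+\|\na W\|\lessapprox\nu^{-2/3}\cF$. If $n\ge1$, the same bound for $u_\theta$ follows from \eqref{div} and Step 1.

If $n=0$, then $(q-\nu\Delta)(u_\theta e_\theta)=f_\theta e_\theta$. The field $f_{2,\perp}$ is axisymmetric, so it vanishes on the axis. Since $H^2(D)\subset C^{1/2}$, we get $|f_{2,\theta}|\lesssim r^{1/2}\|f_2\|_{H^2}$. Using $r\le\varrho+\omega^{1/2}$, we also have $\|r^{1/2}\omega^{-1}\|^2\lesssim\varrho/\rho\lesssim h_0^{-1/3}$. Lemma \ref{scalar} with $j=0$ now gives
\[
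\|u_\theta\|\lesssim(k\rho)^{-1}\|f_1\|+k^{-1}h_0^{-1/6}\|f_2\|_{H^2}\lesssim\nu^{-2/3}\cF .
\]
Together with \eqref{Theta}, this proves \eqref{goal} and Proposition \ref{resolvent}.\qed

\section{Space-time estimates of the linearized NS equations}

From now on $\gamma=\gamma_0\nu^{1/2}$. With all time norms taken over $(0,T)$, set $\|f\|_{Y_T}=\|e^{\gamma t}f\|_{L^2Y}$ and
\begin{align*}
\|u\|_{X_T}={}&\nu^{\frac43}\|e^{\gamma t}u\|_{L^2H^2}+\nu\|e^{\gamma t}\na u\|_{L^2L^2}+\nu^{\frac56}\|e^{\gamma t}\na u\|_{L^\infty L^2}\\
&+\nu^{\frac23}\|e^{\gamma t}(u_\perp,r\pa_zu)\|_{L^2L^2}+\nu^{\frac12}\|e^{\gamma t}x\cdot u\|_{L^2L^2}.
\end{align*}

\begin{proposition}\label{st}
Let $u$ be the strong solution of \eqref{LNS} with divergence free data $u_0\in H^3\cap H^1_0$. Assume that $u_0$ and $f$ have zero average in $z$. Then, uniformly in $T$,
\[
\|u\|_{X_T}+\nu^{\frac13}\|\na p\|_{Y_T}\lessapprox\nu^{\frac12}\|u_0\|_{H^3}+\|f\|_{Y_T}.
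\]
\end{proposition}

\begin{proof}
Let $\chi(t)$ be a fixed compactly supported cutoff with $\chi(0)=1$. Then $\|\chi u_0\|_{X_T}\lesssim\nu^{1/2}\|u_0\|_{H^2}$. The field $u-\chi u_0$ has zero data, and its force differs from $f$ by
\[
\nu\chi\Delta u_0-\big[\chi'u_0+\chi V\pa_zu_0-2\chi(x\cdot u_0)e_z\big].
\]
Measuring the first term in $L^2$ and the bracket in $H^2$, we see that this has $Y_T$ norm at most $C\nu^{1/2}\|u_0\|_{H^3}$. So we may assume $u_0=0$. We extend $f$ by zero for $t>T$.

The linearized operator has compact resolvent and generates an analytic semigroup. By \cite[Theorem 1.1]{CWZ-P}, its spectrum lies in $\{\re s<0\}$ as soon as $\nu(L_z+1)$ is below an absolute constant. By Proposition \ref{resolvent}, it has no eigenvalue with $-\gamma\le\re s\le0$ on fields with zero average in $z$. On such fields the semigroup therefore decays at a rate strictly larger than $\gamma$. We may thus take the Fourier transform of $e^{\gamma t}u$ in time, and each of its modes solves \eqref{res}. Proposition \ref{resolvent} and Plancherel's theorem give all the bounds that are $L^2$ in time.

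For the remaining bound, we repeat the derivation of \eqref{en2} for each mode of $e^{\gamma t}u$. It shows that $\frac d{dt}\|e^{\gamma t}\na u\|^2$ is bounded by the right side of \eqref{en2}, evaluated on $e^{\gamma t}(u,f)$ with the optimal decomposition of $f$. By Proposition \ref{resolvent}, \eqref{gest}, Plancherel's theorem and H\"older's inequality, the time integral of that side is $\lessapprox\nu^{-5/3}\|f\|_{Y_T}^2$. Summing over the modes completes the proof.
\end{proof}

\section{Nonlinear stability}

We now prove Theorem \ref{main}. Write $\beta=\frac43+\vartheta$, where we may assume $0<\vartheta\le\frac1{10}$ and $\e>0$. Set $\eta=\e/\nu\le\nu^{1/3+\vartheta}$.

By the classical local theory, \eqref{NS} has a unique strong solution, which continues as long as its $H^1$ norm stays bounded. Difference quotients in $z$ show that $\pa_zu\in C H^1\cap L^2H^2\cap H^1L^2$ on compact time intervals. With $v=\bar u_\perp$ and $Q=\overline{u_\ne\cdot\na u_\ne}$, the zero mode solves the following system in $D$, with Dirichlet conditions:
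\begin{equation}\label{zero}
\left\{\begin{aligned}
&\pa_tv-\nu\Delta v+\na\bar p=-v\cdot\na v-Q_\perp,\qquad\dv v=0,\\
&\pa_t\bar w-\nu\Delta\bar w=2x\cdot v-v\cdot\na\bar w-Q_z .
\end{aligned}\right.
\end{equation}

\subsection{Straightening the streak}
Let $v_L$ solve the Stokes equations in $D$ with data $v(0)$. Let $w_L$ solve
\[
(\pa_t-\nu\Delta)w_L=2x\cdot v_L,\qquad w_L|_{r=1}=0,\qquad w_L|_{t=0}=0 .
\]
In the slow time $t'=\nu t$ we have $\|v_L\|_{L^\infty H^2}+\|\pa_{t'}v_L\|_{L^2_{t'}H^1_0}\lesssim\e$. The function $\pa_tw_L$ solves the heat equation in $t'$, with force $2x\cdot\pa_{t'}v_L$ and data $2x\cdot v(0)\in H^2\cap H^1_0$. The energy estimate and elliptic regularity give
\begin{equation}\label{wL}
\|\pa_tw_L\|_{L^\infty H^2}\lesssim\e,\qquad\|w_L\|_{L^\infty H^4}\lesssim\eta .
\end{equation}

Put $\mu(t)=1+w_L(t,0)$ and $g=w_L-w_L(t,0)V$. Then $g$ vanishes at the origin and on $\pa D$. Define
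\[
\xi(t,x)=-\frac1{2\mu}\Big(g(t,x)\,x+V(x)\int_0^1(\na g)(t,sx)\,ds\Big),\qquad\Phi_t(x)=x+\xi(t,x).
\]
We have $\xi|_{\pa D}=0$ and $-2\mu\,x\cdot\xi=g$. Therefore
\begin{equation}\label{straight}
V+w_L=\mu\,V\circ\Phi_t+\mu|\xi|^2 .
\end{equation}
By Minkowski's inequality, the map $G\mapsto\int_0^1G(s\,\cdot)\,ds$ is bounded on $L^4(D)$ and on $H^j(D)$ for $j\ge1$. So \eqref{wL} gives
\begin{equation}\label{xi}
\|\xi\|_{L^\infty H^3}\lesssim\eta,\qquad\|\pa_t\xi\|_{L^\infty H^1}\lesssim\e .
\end{equation}
In particular $\Phi_t$ is a diffeomorphism of $\overline D$, and $\Phi_0$ is the identity.

We split $\bar w=w_L+w_1+w_2$, where $w_1,w_2$ vanish at the wall and solve
\begin{align*}
(\pa_t-\nu\Delta)w_1&=2x\cdot(v-v_L)-v\cdot\na(w_L+w_1),&w_1|_{t=0}&=0,\\
(\pa_t-\nu\Delta)w_2&=-v\cdot\na w_2-Q_z,&w_2|_{t=0}&=\bar w(0).
\end{align*}
Let $\varpi=\mu|\xi|^2+w_1$, and
\[
\tilde t=\int_0^t\mu(s)\,ds,\qquad z_0(t)=\int_0^t\varpi\big(s,\Phi_s^{-1}(0)\big)\,ds,\qquad\mathsf D=\operatorname{diag}(D\Phi_t,1),\qquad\mathsf M=(\det\mathsf D)\,\mathsf D^{-1}.
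\]
We define $(\tilde u,\tilde p)$ by
\[
u_\ne(t,x,z)=\mathsf M(t,x)\,\tilde u\big(\tilde t,\Phi_t(x),z-z_0(t)\big),\qquad p_\ne(t,x,z)=\tilde p\big(\tilde t,\Phi_t(x),z-z_0(t)\big).
\]
This is the Piola transform, so $\dv\tilde u=0$. Also $\tilde u|_{r=1}=0$ and $\tilde u(0)=(u_0)_\ne$. The transform commutes with $\pa_z$ and does not mix $u_\perp$ with $w$. By \eqref{xi}, it and its inverse are uniformly bounded on $H^j(\Omega)$ for $j\le2$.

Let $T$ be such that
\begin{equation}\label{boot}
\|\pa_z\tilde u\|_{X_T}\le\nu^{\frac12-\frac\vartheta8}\e .
\end{equation}
This holds for small $T$. We work on the corresponding interval of $t$ and show that \eqref{boot} improves itself.

\subsection{Estimates of the zero mode}
Since $u_\ne$ has zero average in $z$, Sobolev's inequalities in $z$ and in $x$ give, with $a=3\vartheta/4$,
\[
\|Q\|_{L^2}+\|\pa_z(u_\ne\cdot\na u_\ne)\|_{L^2}\lesssim\|\pa_zu_\ne\|_{L^2_zL^\infty_x}\|\pa_zu_\ne\|_{H^1}\lesssim\|\pa_zu_\ne\|_{H^1}^{2-a}\|\pa_zu_\ne\|_{H^2}^a .
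\]
We take one $H^1$ factor in $L^\infty_t$ and the rest in $L^2_t$. By \eqref{boot},
\begin{equation}\label{NL}
\big\|e^{\gamma\tilde t}\big(Q,\pa_z(u_\ne\cdot\na u_\ne)\big)\big\|_{L^2L^2}\lesssim\nu^{-\frac{11}6-\frac a3}\,\nu^{1-\frac\vartheta4}\e^2\le\nu^{\frac12+\frac\vartheta2}\e .
\end{equation}

We next use the $H^1$ energy estimate for $v$, $w_2$ and $\bar w$, with the weight $e^{c_0\nu t}$. The transport terms are absorbed because $\|v\cdot\na G\|_{L^2}\lesssim\|v\|_{H^1}\|G\|_{H^2}$ and $\e\ll\nu$. By \eqref{NL} and a continuity argument for $v$,
\begin{equation}\label{zero1}
\|e^{c_0\nu t}(v,w_2,\nu\bar w)\|_{L^\infty H^1}+\nu^{1/2}\|e^{c_0\nu t}v\|_{L^2H^2}\lesssim\e .
\end{equation}

The field $v-v_L$ has zero data and is forced by $-\dv(v\otimes v+\overline{u_{\ne,\perp}\otimes u_{\ne,\perp}})$. The $L^2$ energy estimate and Ladyzhenskaya's inequality in $D$ give
\begin{align*}
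\|v-v_L\|_{L^\infty L^2}&\lesssim\nu^{-\frac12}\big(\|v\|_{L^\infty L^2}\|\na v\|_{L^2L^2}+\|u_{\ne,\perp}\|_{L^2L^2}\|\na u_\ne\|_{L^\infty L^2}\big)\\
&\lesssim\nu^{-1-\frac\vartheta4}\e^2\le\nu^{\frac13}\e .
\end{align*}
Define $p_0>2$ by $\frac2{3p_0}=\frac13-\frac\vartheta2$. Interpolation with the $H^1$ bound gives $\|v-v_L\|_{L^\infty L^{p_0}}\lesssim\nu^{1/3-\vartheta/2}\e$. The Dirichlet heat semigroup of $D$ maps $L^{p_0}$ to $W^{1,\infty}$ with norm at most $Ct^{-1/2-1/p_0}e^{-t/C}$, which is integrable. Therefore
\[
\|w_1\|_{L^\infty W^{1,\infty}}\lesssim\eta\big(\nu^{\frac13-\frac\vartheta2}+\eta+\|w_1\|_{L^\infty W^{1,\infty}}\big).
\]
The same estimate shows that the Duhamel map for $w_1$ is a contraction in this norm, so the norm is finite. We conclude that
\begin{equation}\label{varpi}
\|\varpi\|_{L^\infty W^{1,\infty}}\lesssim\nu^{\frac23+\frac\vartheta2}.
\end{equation}

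\subsection{Estimates of the nonzero modes}
Let $S=\mu V\circ\Phi_t$ and $\mathsf b=(v,w_2)$. By \eqref{straight}, the $z$-average of the full velocity is $(S+\varpi)e_z+\mathsf b$. The definition of $\mathsf M$ gives the exact identity
\[
\mu^{-1}\mathsf M^{-1}\big(S\pa_zu_\ne+(u_\ne\cdot\na S)e_z\big)=V\pa_z\tilde u+(\tilde u\cdot\na V)e_z,
\]
where the right side is evaluated in the new variables. We multiply the equation of $u_\ne$ by $\mu^{-1}\mathsf M^{-1}$. Then $(\tilde u,\tilde p)$ solves \eqref{LNS} with the force $f^{(1)}+\dots+f^{(5)}$, where
\begin{align*}
f^{(1)}&=\nu\big(\mu^{-1}\mathsf M^{-1}\Delta u_\ne-\Delta\tilde u\big),\\
f^{(2)}&=-\mu^{-1}\pa_t\xi\cdot\na\tilde u-\mu^{-1}\mathsf M^{-1}\big((\pa_t\mathsf M)\tilde u+\mathsf b\cdot\na u_\ne+u_\ne\cdot\na\mathsf b\big),\\
f^{(3)}&=\big(I-\mu^{-1}\mathsf M^{-1}\mathsf D^{T}\big)\na\tilde p,\\
f^{(4)}&=-\mu^{-1}(\varpi-z_0')\pa_z\tilde u-\mu^{-1}\mathsf M^{-1}(u_\ne\cdot\na\varpi)e_z,\\
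f^{(5)}&=-\mu^{-1}\mathsf M^{-1}(u_\ne\cdot\na u_\ne)_\ne .
\end{align*}
All the coefficients are independent of $z$.

By the chain rule and \eqref{xi},
\[
|f^{(1)}|\lesssim\nu\big(\eta|\na^2\tilde u|+|\na^2\xi||\na\tilde u|+(|\na^3\xi|+|\na^2\xi|^2)|\tilde u|\big).
\]
We use $H^1(D)\subset L^4$ and $H^2(D)\subset L^\infty$ on each cross section, together with \eqref{xi} and \eqref{zero1}. This gives
\[
\|\pa_zf^{(1)}\|_{L^2}+\|\pa_zf^{(2)}\|_{L^2}\lesssim\e\|\pa_z\tilde u\|_{H^2}\le\nu^\vartheta\,\nu^{\frac43}\|\pa_z\tilde u\|_{H^2}.
\]
The matrix in $f^{(3)}$ has norm $O(\eta)$ in $H^2(D)$. Multiplication by it has norm $O(\eta)$ on $L^2(\Omega)$ and on $H^2(\Omega)$, and hence on $Y$. So
\[
\|\pa_zf^{(3)}\|_Y\lesssim\nu^\vartheta\,\nu^{\frac13}\|\na\pa_z\tilde p\|_Y .
\]
In the new variables $\varpi-z_0'$ vanishes on the axis. So \eqref{varpi} gives
\[
\|\pa_zf^{(4)}\|_{L^2}\lesssim\nu^{\frac\vartheta2}\,\nu^{\frac23}\|(\pa_z\tilde u_\perp,r\pa_z^2\tilde u)\|_{L^2}.
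\]
The term $f^{(5)}$ is bounded by \eqref{NL}.

Let $\mathcal N=\|\pa_z\tilde u\|_{X_T}+\nu^{1/3}\|\na\pa_z\tilde p\|_{Y_T}$, which is finite. Proposition \ref{st}, applied to $\pa_z\tilde u$, gives
\[
\mathcal N\le C\Lambda^C\big(\nu^{1/2}\e+\nu^{\vartheta/2}\mathcal N\big).
\]
For small $\nu$ we conclude that
\[
\mathcal N\le2C\Lambda^C\nu^{1/2}\e\le\tfrac12\nu^{\frac12-\frac\vartheta8}\e .
\]
By continuity, this bound and \eqref{zero1} hold on the whole interval of existence. The $H^1$ norm of $u$ therefore stays bounded, and the solution is global. Finally, $\tilde t\ge t/2$, and $x\cdot u_\ne$ differs from $\Phi_t(x)\cdot\tilde u$ by $O(\eta|\tilde u_\perp|)$. So the bound on $\mathcal N$ and \eqref{zero1} give the estimates of Theorem \ref{main}.\qed

\section{Estimates related to the Airy function}

In this section we prove Lemma \ref{corr}. Let $A_0(t)=\int_{e^{i\pi/6}t}^\infty\operatorname{Ai}(s)\,ds$. We use the following facts from \cite[Lemmas 8.1 and 8.2 of the arXiv version]{CLWZ}, which rest on Romanov's work \cite{Rom}. The function $A_0$ has no zero in $\{\im t\le0\}$, and there $\Upsilon=-A_0'/A_0$ satisfies
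\begin{equation}\label{airy}
1+|t|^{1/2}\lesssim\re\Upsilon(t)\le|\Upsilon(t)|\lesssim1+|t|^{1/2}.
\end{equation}

{\bf Step 1.} The profile.

Put $y=1-r$ and
\[
L=(2k/\nu)^{1/3},\qquad t_0=\tfrac12L(c-1)-i\kappa^2L^{-2},\qquad A=L(1+|t_0|^{1/2}).
\]
By \eqref{range}, $\kappa+h_0^{-1/3}\lesssim A\lesssim h_0^{-1/2}$. The function
\[
a(y)=\operatorname{Ai}\big(e^{i\pi/6}(t_0+Ly)\big)\big/\operatorname{Ai}\big(e^{i\pi/6}t_0\big)
\]
satisfies $a(0)=1$ and
\begin{equation}\label{aeq}
-\nu(a''-\kappa^2a)+ik(c-1+2y)a=0 .
\end{equation}
Let $E(y)=A_0(t_0+Ly)/A_0(t_0)=\exp\big(-\int_0^{Ly}\Upsilon(t_0+t)\,dt\big)$. The inequality $|t_0+t|\ge|t_0|/2$ holds on at least one third of any interval $[0,Ly]$. So \eqref{airy} gives $|E(y)|\le e^{-c_1Ay}$ for an absolute constant $c_1>0$. Moreover,
\[
a(y)=-\frac{E'(y)}{L\Upsilon(t_0)}=\frac{\Upsilon(t_0+Ly)}{\Upsilon(t_0)}E(y),\qquad\text{so}\qquad|a(y)|\lesssim e^{-c_1Ay/2}.
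\]
Integrating by parts and using $\kappa\le A$, we obtain
\begin{equation}\label{moment}
\Big|\int_0^\infty e^{-\kappa y}a\,dy\Big|=\frac1{L|\Upsilon(t_0)|}\Big|1-\kappa\int_0^\infty e^{-\kappa y}E\,dy\Big|\ge\frac1{L|\Upsilon(t_0)|}\,\frac{c_1A}{\kappa+c_1A}\gtrsim\frac1A .
\end{equation}

{\bf Step 2.} The errors.

Let $\chi_1(y)$ be a fixed cutoff, equal to $1$ near $0$ and supported in $y\le\frac12$. Set $Z_b=\chi_1a$, and let $W_b\in H^1_0$ solve $\Delta_1W_b=Z_b$. For $G$ supported in $y\le\frac12$, Hardy's inequality gives $\|G\|_{-1}\lesssim\|yG\|$. Thus $\|W_b\|_1\lesssim\|yZ_b\|\lesssim A^{-3/2}$.

We have $2\Delta-\Delta_1^*=\Delta_1-\tau$. For $r\ge\frac12$, the functions $\sigma,\sigma',\tau$ are bounded, and
\[
b/r^2=\kappa^2+O(n^2y),\qquad q=ik(c-1+2y)-iky^2-\gamma .
\]
We use \eqref{aeq}, and write the terms that contain $a'$ in divergence form. Each of the two errors in Lemma \ref{corr} is then at most a constant times
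\[
\big\|(\nu+\nu n^2y^2+ky^3+\gamma y)\,a\big\|_{L^2(0,\infty)}\lesssim\nu A^{-1/2}+\nu^{1/2}A^{-3/2}\lesssim(\nu k)^{1/2}A^{-3/2}.
\]

{\bf Step 3.} The slip.

Let $\varphi=\chi_1e^{-\kappa y}$. Green's formula gives
\[
W_b'(1)=\langle Z_b,\varphi\rangle-\langle W_b,\Delta_1^*\varphi\rangle .
\]
The first term equals $\int_0^\infty e^{-\kappa y}a\,dy+O(A^{-2})$. Since $|\Delta_1^*\varphi|\lesssim(\kappa+\kappa^2y)e^{-\kappa y}$, the second is at most $C\kappa^{1/2}\|W_b\|\lesssim A^{-3/2}$. As $A\gtrsim\nu^{-1/3}$ is large, \eqref{moment} gives $|W_b'(1)|\gtrsim A^{-1}$.\qed

\section{Appendix}

\begin{lemma}\label{weight}
Assume \eqref{range}, and let $\omega=|\phi|+\rho$ for some $\rho\ge\nu^2$. If $g$ is a function of mode $(n,k)$ with $n\ge1$, then
\[
|g(r)|^2\lesssim\frac{\|g\|_1^2}{n+kr},\qquad\|\omega^{-j}g\|\lesssim\rho^{\frac12-j}N^{-\frac12}\|g\|_1\quad(1\le j\le2).
\]
If $g$ is a function or a vector field of mode $(n,k)$ with $n\ge0$, then
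\[
\|\omega^{-1/2}g\|\lesssim\Lambda N^{-1/2}\|g\|_{H^1}.
\]
\end{lemma}

\begin{proof}
The first bound follows from
\begin{equation}\label{loc}
|g(r)|^2\lesssim\int_{r/2}^r\big(s^{-1}|g|^2+|g||g'|\big)\,ds .
\end{equation}
For every $t>0$ we have
\[
\int_{|\phi|\le t}\frac{r\,dr}{n+kr}\lesssim\frac tN .
\]
Indeed, if $t\le c/2$, then $n+kr\gtrsim N$ on this set. If $t>c/2$, the set lies in $\{r^2\le3t\}$, and the integral is at most $Ct/(n+k\sqrt t)$. Hence
\begin{equation}\label{dy}
\int_{|\phi|\le t}|g|^2r\,dr\lesssim tN^{-1}\|g\|_1^2 .
\end{equation}
Summing over $t=2^i\rho$ gives the second bound. It also gives the third for functions with $n\ge1$, with $\Lambda^{1/2}$ in place of $\Lambda$, because only $O(\Lambda)$ values of $i$ occur.

For a function with $n=0$ we have $|g(r)|^2\lesssim(1+|\log r|)(1+kr)^{-1}\|g\|_{H^1}^2$. This follows from \eqref{loc} if $kr\ge1$, and by integrating $g'$ from $r$ to $1$ otherwise. The region $r\le\nu^3$ contributes $O(\nu^5)\|g\|_{H^1}^2$ to the integral in \eqref{dy}. So \eqref{dy} holds for $t\ge\nu^2$ with an extra factor $\Lambda$, and the third bound follows. For a vector field, apply the result to $g_1\pm ig_2$ and $g_z$, whose angular numbers are $n\pm1$ and $n$.
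\end{proof}

\begin{lemma}\label{hardy}
Let $n\ge1$, $R>0$ and $v=\psi-\psi(R)(r/R)^n$. Then
\[
\int_0^R\frac{4|v|^2}{R^2-r^2}\,r\,dr\le\frac12\int_0^R\Big(|\psi'|^2+\frac{n^2}{r^2}|\psi|^2\Big)r\,dr .
\]
\end{lemma}

\begin{proof}
We have subtracted the harmonic extension of the boundary value, so the Dirichlet integral of $v$ is at most that of $\psi$. The positive function $v_0=r^n(R^2-r^2)$ satisfies
\[
-v_0''-\frac{v_0'}r+\frac{n^2}{r^2}v_0=\frac{4(n+1)}{R^2-r^2}\,v_0 .
\]
Thus, for $v$ compactly supported in $(0,R)$,
\[
\int_0^R\Big(|v'|^2+\frac{n^2}{r^2}|v|^2-\frac{4(n+1)|v|^2}{R^2-r^2}\Big)r\,dr=\int_0^Rv_0^2\,|(v/v_0)'|^2\,r\,dr\ge0 .
\]
The general case follows by density, and $n+1\ge2$. A related inequality is used in \cite{CWZ-P}.
\end{proof}

\begin{lemma}\label{trace}
Let $W,Z\in H^1_0$ with $\Delta_1W=Z$. For $0<d\le\frac12$,
\[
|W'(1)|\lesssim d^{3/2}\|Z\|_1+d^{-1/2}\|Z\|_{-1}.
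\]
\end{lemma}

\begin{proof}
Pairing the equation with $\pi_d=(1-(1-r)/d)_+$ gives
\[
|W'(1)|\lesssim d^{1/2}\|Z\|+(d^{-1/2}+\kappa d^{1/2})\|W\|_1 .
\]
It remains to use $\|W\|_1\lesssim\|Z\|_{-1}\le\kappa^{-1}\|Z\|$ and $\|Z\|^2\le\|Z\|_1\|Z\|_{-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi, {\it On the stability threshold for the 3D Couette flow in Sobolev regularity}, Ann. of Math. 185 (2017), 541--608.

\bibitem{CDLZ} Q. Chen, S. Ding, Z. Lin and Z. Zhang, {\it Nonlinear stability for 3-D plane Poiseuille flow in a finite channel}, arXiv:2310.11694.

\bibitem{CLSZ} Q. Chen, H. Li, S. Shen and Z. Zhang, {\it Asymptotic stability of the symmetric flow via inviscid damping and enhanced dissipation}, arXiv:2510.18361.

\bibitem{CLWZ} Q. Chen, T. Li, D. Wei and Z. Zhang, {\it Transition threshold for the 2-D Couette flow in a finite channel}, Arch. Ration. Mech. Anal. 238 (2020), 125--183.

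\bibitem{CWZ-P} Q. Chen, D. Wei and Z. Zhang, {\it Linear stability of pipe Poiseuille flow at high Reynolds number regime}, Comm. Pure Appl. Math. 76 (2023), 1868--1964; arXiv:1910.14245.

\bibitem{CWZ-C} Q. Chen, D. Wei and Z. Zhang, {\it Transition threshold for the 3D Couette flow in a finite channel}, Mem. Amer. Math. Soc. 296 (2024), no. 1478.

\bibitem{HJM} B. Hof, A. Juel and T. Mullin, {\it Scaling of the turbulence transition threshold in a pipe}, Phys. Rev. Lett. 91 (2003), 244502.

\bibitem{LSZ} Z. Li, S. Shen and Z. Zhang, {\it Asymptotic stability threshold of the 2-D monotone shear flow with no-slip boundary condition}, arXiv:2603.01797.

\bibitem{LLP} J.-G. Liu, J. Liu and R. L. Pego, {\it Stability and convergence of efficient Navier--Stokes solvers via a commutator estimate}, Comm. Pure Appl. Math. 60 (2007), 1443--1487.

\bibitem{Mes} A. Meseguer, {\it Streak breakdown instability in pipe Poiseuille flow}, Phys. Fluids 15 (2003), 1203--1213.

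\bibitem{PM} J. Peixinho and T. Mullin, {\it Finite-amplitude thresholds for transition in pipe flow}, J. Fluid Mech. 582 (2007), 169--178.

\bibitem{Rey} O. Reynolds, {\it An experimental investigation of the circumstances which determine whether the motion of water shall be direct or sinuous, and of the law of resistance in parallel channels}, Phil. Trans. R. Soc. Lond. 174 (1883), 935--982.

\bibitem{Rom} V. A. Romanov, {\it Stability of plane-parallel Couette flow}, Funct. Anal. Appl. 7 (1973), 137--146.

\bibitem{TCH} L. N. Trefethen, S. J. Chapman, D. S. Henningson, A. Meseguer, T. Mullin and F. T. M. Nieuwstadt, {\it Threshold amplitudes for transition to turbulence in a pipe}, Numerical Analysis Report, Oxford University, 2000.

\bibitem{TTRD} L. N. Trefethen, A. E. Trefethen, S. C. Reddy and T. A. Driscoll, {\it Hydrodynamic stability without eigenvalues}, Science 261 (1993), 578--584.

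\bibitem{WZ} D. Wei and Z. Zhang, {\it Transition threshold for the 3D Couette flow in Sobolev space}, Comm. Pure Appl. Math. 74 (2021), 2398--2479.

\end{thebibliography}

\end{document}
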